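\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}

\def\CC{\mathbb{C}}\def\PP{\mathbb{P}}\def\QQ{\mathbb{Q}}\def\ZZ{\mathbb{Z}}
\def\bS{\mathbb{S}}
\def\cO{\mathcal{O}}\def\cN{\mathcal{N}}\def\cH{\mathcal{H}}\def\cP{\mathcal{P}}
\def\cF{\mathcal{F}}\def\cS{\mathcal{S}}\def\cK{\mathcal{K}}\def\cZ{\mathcal{Z}}
\def\fa{\mathfrak a}\def\fc{\mathfrak c}\def\fe{\mathfrak e}\def\fl{\mathfrak l}
\def\fn{\mathfrak n}\def\fso{\mathfrak{so}}\def\fsl{\mathfrak{sl}}
\DeclareMathOperator{\SU}{SU}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SO}{SO}
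\DeclareMathOperator{\Spin}{Spin}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Sing}{Sing}

\title{Coble hypersurfaces in genus four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the orbital degeneracy loci of any stable spinor in sixteen dimensions with the Kummer variety and the two moduli spaces of rank two bundles of an explicit genus four curve. This proves conjectures of Gruson--Sam--Weyman and of Benedetti--Bolognesi--Faenzi--Manivel. For every non-hyperelliptic genus four curve, we show that the even moduli space is the singular scheme of a unique quartic, which settles a conjecture of Oxbury and Pauly. The corresponding uniqueness conjecture for the odd moduli space is false.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Kummer threefold of a non-hyperelliptic genus three curve $C$ is the singular locus of Coble's quartic, and this quartic is the moduli space $\SU_C(2)$ of semistable rank two bundles with trivial determinant \cite{NR2}. In genus four, $\SU_C(2)$ has codimension six in $\PP^{15}$, and one expects it to become a singular locus in its turn. This expectation has two sources: the Heisenberg invariant quartic of Oxbury and Pauly \cite{OP}, and the exceptional Lie algebra $\fe_8$ \cite{GSW,BBFM}.

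\smallskip
Consider the grading $\fe_8=\fso_{16}\oplus\Delta$, where $\Delta$ is a half-spin representation. Call $v\in\Delta$ \emph{stable} if it is regular semisimple in $\fe_8$. By \cite{Th}, the invariants of $\Delta$ have homogeneous generators $p_2,\ldots,p_{30}$, indexed by their degrees, such that the curve
\begin{equation}\label{thorne}
y^3=x^5+y(p_2x^3+p_8x^2+p_{14}x+p_{20})+p_{12}x^3+p_{18}x^2+p_{24}x+p_{30}
\end{equation}
is smooth exactly when $v$ is stable. Adding a point $p$ at infinity gives a genus four curve with a vanishing theta-null $\cO(3p)$. On the other hand, $v$ is a section of spinor bundles on the quadric $\QQ^{14}$ and on the orthogonal Grassmannian $OG(2,16)$. It has orbital degeneracy loci, indexed by their codimensions,
$$D_{Y_{14}}(v)\subset D_{Y_{10}}(v)\subset D_{Y_5}(v)\subset Qu_v\subset\QQ^{14},\qquad D_{Z_{16}}(v)\subset Q_v\subset OG(2,16).$$
The quartics $Qu_v$ and the quadrics $Q_v$ are parametrized by the two G\"opel varieties of type $E_8$ in \cite{BBFM}. Two conjectures in \cite[\S 9.5]{BBFM} predict, for general $v$, what the smaller loci are, and that they determine these hypersurfaces. We settle all parts of both conjectures.

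\begin{thm}\label{A}
Let $v\in\Delta$ be any stable spinor, and $(C,p)$ the pointed curve \eqref{thorne}. As schemes, the degeneracy loci of $v$ are the following.
$$\begin{array}{c|l|l}
\text{locus}&\text{variety}&\text{embedding}\\ \hline\hline
D_{Y_{14}}(v)&256\text{ points}&\text{singular points of the Kummer variety}\\
D_{Y_{10}}(v)&J(C)/\pm1&\text{by the linear system }|2\Theta|\\
D_{Y_5}(v)&\SU_C(2)&\text{by the theta map}\\
D_{Z_{16}}(v)&\SU_C(2,\cO_C(p))&\text{as the family of Hecke lines at }p
\end{array}$$
\end{thm}

The uniqueness of $Qu_v$ is a special case of a statement that holds for all non-hyperelliptic curves.

\begin{thm}\label{B}
Let $C$ be any non-hyperelliptic curve of genus four. Let $Z=\PP^{15}$ if $C$ has no vanishing theta-null, and otherwise let $Z$ be the unique quadric containing $\SU_C(2)$. There is exactly one quartic hypersurface of $Z$ that is singular along $\SU_C(2)$, and its singular scheme is $\SU_C(2)$.
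\end{thm}

For $Z=\PP^{15}$, the last assertion was conjectured by Oxbury and Pauly \cite{OP}. In contrast, $Q_v$ is not the only quadric singular along the odd moduli space. Embed $OG(2,16)$ in $\PP(\fso_{16})$ and let $\langle\,,\rangle$ be the Killing form of $\fe_8$.

\begin{thm}\label{C}
For $v$ stable and $k=4,6,8$, the quadrics $G_k(\ell)=\langle\ell,\ad(v)^k\ell\rangle$ on $OG(2,16)$ are singular along $D_{Z_{16}}(v)$. The first one is $Q_v$. For general $v$ they are linearly independent.
\end{thm}

We do not determine whether they span all the quadrics with this property. The proof of Theorem~\ref{A} goes through the following steps.
\begin{itemize}
\item A slice computation yields a smooth double cover of $D_{Y_{10}}(v)$ (\S\ref{s14}).
\item The holomorphic Lefschetz formula shows that this cover is an abelian variety (\S\ref{sab}).
\item On a Kostant section, we find the curve \eqref{thorne} inside it (\S\ref{scurve}).
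\item Translates of the curve span linear spaces in $D_{Y_5}(v)$, which forces this locus to be $\SU_C(2)$ (\S\ref{smod}).
\end{itemize}
Theorem \ref{B} is proved independently in \S\ref{squartic}, and Theorem \ref{C} in \S\ref{squadric}.

\medskip\noindent{\it Relation to previous work.}
The loci in $\QQ^{14}$ and their conjectural relation to genus four curves go back to \cite{GSW}. Their Hilbert polynomials are checked to be the expected ones in \cite{BBFM}; we do not use that computation. The same paper mentions unpublished work of Rains and Sam in this direction, which we have not seen. The genus three analogue of the last line of Theorem \ref{A} is in \cite{CQ}, from which we borrow the idea of using Hecke lines. For curves with no vanishing theta-null, \cite{OP} constructs the quartic and proves its uniqueness among Heisenberg invariant quartics. The method of restricting to Prym varieties comes from \cite{vGP,OP}.

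\section{Preliminaries}

\subsection{Spinors and degeneracy loci}
We work over $\CC$. Let $V=E\oplus E^\vee$ with $\dim E=8$, with quadratic form $q$ and quadric $\QQ=\QQ^{14}$. Let $G_0=\Spin(V)$, and let $\Delta=\wedge^-E$ and $\Delta'=\wedge^+E$ be the odd and even parts of the exterior algebra. The stabilizer $H\subset G_0$ of a stable spinor is a finite Heisenberg group, acting on $V$ by the Schr\"odinger representation \cite[\S\S 9.2--9.3]{BBFM}. It acts on $\PP(V)$ through $\bar H\simeq\ZZ_2^8$, and each nontrivial element of $\bar H$ has two copies of $\PP^7$ as its fixed locus. We denote by $\fc\subset\Delta$ a Cartan subspace, and by $W_\fc=W(E_8)$ its Weyl group.

The fiber of the spinor bundle at an isotropic space $U$ is $\Delta_U=\Delta/U\cdot\Delta'$. It equals $\wedge^-(E/U)$ when $U\subset E$. Let $v_U\in\Delta_U$ be the image of $v$. The stabilizer of $U$ acts on $\Delta_U$ through its Levi quotient, and an invariant subvariety $Y$ defines the locus $D_Y(v)=\{U: v_U\in Y\}$. In the same way, an equivariant finite map $\tilde Y\to Y$ defines a finite map $D_{\tilde Y}(v)\to D_Y(v)$.

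When $\dim U=1$, the Levi group $G_1$ is isogenous to $\CC^*\times\Spin_{14}$ and has finitely many orbits \cite{Po}. Those of codimension at most $14$ are $O_0,O_1,O_5,O_{10},O_{14}$, where $O_i$ has codimension $i$ and closure $Y_i$. The hypersurface $Y_1$ is defined by an irreducible octic $\Phi$, which induces the equation of $Qu_v$. When $\dim U=2$, $Z_{16}$ is the cone of pure spinors. We abbreviate
$$T_v=D_{Y_{14}}(v),\qquad X_v=D_{Y_{10}}(v),\qquad M_v=D_{Y_5}(v),\qquad N_v=D_{Z_{16}}(v).$$
Recall that the annihilator in $\CC^{2n}$ of a nonzero half-spinor has dimension $n$ if the spinor is pure, and at most $n-4$ otherwise.

The next argument is the one used for Hessenberg varieties in \cite{GKM}.

\begin{lemma}\label{transv}
If $v$ is stable and $U\ne0$, the map $G_0\to\Delta_U$, $g\mapsto(gv)_U$, is smooth. Hence $D_Y(v)$ is empty or has the same codimension as $Y$, and its singularities are those of $Y$.
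\end{lemma}

\begin{proof}
A linear form killing the image of the differential at $g$ is an element $\xi\in(U\cdot\Delta')^\perp\subset\Delta$ orthogonal to $[\fso(V),gv]$. So $\xi$ commutes with $gv$ and is semisimple. But a one-parameter subgroup contracts $(U\cdot\Delta')^\perp$ to zero, so $\xi$ is also nilpotent.
\end{proof}

\begin{lemma}\label{conn}
Let $k=\dim U$, and let $O\subset\Delta_U$ be an orbit whose boundary has codimension at least two in $\bar O$. Fix $y\in O$. Suppose that for each $r$, the conormal vectors $\xi$ to $O$ at $y$ such that $\dim\,(U^\perp/U)\cdot\xi=r$ form a set of projective dimension at most $kr-2$. Let $\tilde Y$ be the normalization of $\bar O$ in a connected equivariant \'etale cover of $O$. Then $D_{\tilde Y}(v)$ is nonempty and connected for all $v$.
\end{lemma}

\begin{proof}
These loci are the fibers of a projective morphism $\cZ\to\Delta$, with $\cZ$ normal and irreducible. If $v_U=y$, write $v=y+\sum_{i=1}^k u_i\wedge w_i+\cdots$, where $(w_i)$ is a basis of $U$. The image of the derivative of the section $v$ at $U$ contains the vectors $z\cdot u_i$, for $z\in U^\perp/U$. Their orthogonality to a given $\xi$ imposes $kr$ linear conditions on $v$. So $\cZ\to\Delta$ is smooth outside a subset of codimension two, and in particular surjective. The finite part of its Stein factorization is then \'etale in codimension one. It is trivial by purity, since $\Delta$ is simply connected.
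\end{proof}

\begin{coro}\label{irr}
For $v$ stable, $M_v$ is irreducible of dimension nine, and $N_v$ is a smooth connected Fano ninefold with canonical bundle $\cO(-2)$.
\end{coro}

\begin{proof}
For $O_5$, the conormal directions form a $\PP^4$ and $r\ge7$. So the normalization of $M_v$ is connected. For $Z_{16}$ they form $\PP(\wedge^0\CC^6\oplus\wedge^2\CC^6)=\PP^{15}$. The pure ones, with $r=6$, form a nine-dimensional cone over $G(2,6)$, and $r\ge10$ for the others. So $N_v$ is connected. It is smooth since $v_U$ never vanishes, by Lemma \ref{transv}.

Let $h$ be the hyperplane class. The spinor bundle $\cS\simeq\cS^\vee(1)$ has $c_1=16h$. On $N_v$ it is filtered with quotients $\wedge^{2i}\cK^\vee$, $0\le i\le3$, where the rank six bundle $\cK$ is the annihilator of $v_U$. Hence $c_1(\cK^\vee)=h$ rationally. The normal bundle consists of the last two quotients, so its first Chern class is $11h$, while $OG(2,16)$ has index $13$.
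\end{proof}

\subsection{Rank two bundles}
Let $C$ be a non-hyperelliptic genus four curve with Jacobian $J$, and let $M=\SU_C(2)$. We will use the following known facts.
\begin{enumerate}
\item[(M1)] $M$ is a normal Gorenstein ninefold with rational singularities, and $\omega_M=\cO(-4)$ \cite{DN}. The system $|\cO(1)|$ embeds it in $|2\Theta|=\PP^{15}$ \cite{Be1,BV,vGI}. Its singular locus, the complement of the stable locus $M^s$, is the image $X$ of the Kummer map $\pi:J\to\PP^{15}$. The Verlinde formula gives $h^0(\cO_M(k))=16,136,800,3611,13328$ for $k=1,\ldots,5$.
\item[(M2)] For $L\in J^1$, the nonsplit extensions of $L$ by $L^{-1}$ form a linear space $\Pi(L)\simeq\PP^4$ in $M$. It is spanned by the curve $\{\pi(L(-c)):c\in C\}$, which is its set-theoretic intersection with $X$ \cite{LN,OPP}. As $C$ is not hyperelliptic, this curve determines $L$.
\item[(M3)] For $F\in\SU_C(2,\cO(c))$, the kernels of the surjections $F\to\cO_c$ form a line in $M$, called a \emph{Hecke line at $c$}. Every line in $M^s$ through a general point is a Hecke line \cite[Theorem 1]{Sun}, for a unique pair $(c,F)$ \cite[\S5]{NR1}. The variety $\SU_C(2,\cO(c))$ has Picard group $\ZZ$ and index two, and the ample generator has $120$ sections \cite{DN,Be1}.
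\item[(M4)] A general rank two bundle of degree one has no line subbundle of degree $\ge0$, and exactly $16$ of degree $-1$ \cite{LN,Ox}.
\end{enumerate}

\section{Spinors in fourteen dimensions}\label{s14}

We index a basis $(e_i)$ of $E$, and the dual basis $(f_i)$, by $i\in\{0,1,2,3,4,5,6,8\}$. These indices will later serve as weights. Let $o=[e_8]\in\QQ$, let $\bS=\Delta_o=\wedge^-\langle e_0,\ldots,e_6\rangle$, and let $\fl$ be the Lie algebra of $G_1$.

\subsection{A transverse slice}
Put
$$y_0=e_{356}+e_{01256}+e_{01346}+e_{02345},\qquad W=\langle e_0,e_3,e_5,e_6\rangle.$$
Grade $\bS=\bigoplus_{k=0}^4\bS_k$ by the degree in $W$. Then $\bS_k=\wedge^kW\otimes\Sigma$ for $k$ odd and $\bS_k=\wedge^kW\otimes\Sigma'$ for $k$ even, where $\Sigma,\Sigma'$ are half-spin modules for $W^\perp/W=\CC^6$. Let $t$ be the character $\CC e_8$. As representations of the Levi subgroup of the flag $\CC e_8\subset\CC e_8\oplus W$,
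$$\det\Sigma=(t\det W)^{-2},\qquad\Sigma'=\Sigma^\vee\otimes(t\det W)^{-1},\qquad\CC^6=\wedge^2\Sigma\otimes t\det W.$$
Let $R$ be the stabilizer of $y_0$ in this Levi subgroup, and put $B=W\otimes t^{-1}\subset T_o\QQ$. The tensor $y_0\in\bS_3$ has rank four, so it identifies $\Sigma$ with $\wedge^3W^\vee$. It follows that $R\to\GL(B)$ is onto with finite kernel, that $\det B=t^{-2}$, and that
$$\bS_0=\wedge^3B,\quad\bS_1=B\otimes B,\quad\bS_2=B^\vee\otimes\wedge^2B,\quad\bS_3=B^\vee\otimes B,\quad\bS_4=B^\vee.$$

\begin{prop}\label{slice}
The spinor $y_0$ belongs to $O_{14}$. Its stabilizer in $G_1$ preserves $W$ and has reductive part of type $\mathfrak{gl}_4$. The space $\fl y_0$ contains $\bS_2\oplus\bS_3\oplus\bS_4$ and has complement $\fn=S^2B\oplus\wedge^3B$. After rescaling the two summands,
$$\Phi(y_0+(S,w))=\det S-S(w,w)\qquad\text{for }(S,w)\in\fn.$$
\end{prop}

\begin{proof}
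The part of $\fl$ of nonnegative degree maps onto $\bS_3\oplus\bS_4$. The other two graded pieces are $\wedge^2W^\vee=\wedge^2B$ and $W^\vee\otimes\CC^6=B^\vee\otimes\wedge^2B$. The first is irreducible and does not kill $y_0$. The second has irreducible summands of dimensions $20$ and $4$. Since $z\mapsto zf_0y_0$ is injective on $\CC^6$, the larger summand injects. So the orbit has dimension between $46$ and $50$. It must be $O_{14}$, and both pieces inject. This gives $\fl y_0$ and $\fn$. The stabilizer in $\fl$ is the sum of $\mathrm{Lie}(R)$ and the nilradical $\ker(W\otimes\CC^6\to\bS_4)\oplus\wedge^2W$. The common kernel of this nilradical on $\CC^{14}$ is $W$, so the stabilizer of $y_0$ preserves $W$.

The center of $R$ contracts $\fn$, so the action map $G_1\times(y_0+\fn)\to\bS$ is smooth. The octic has weight $t^{-4}=(\det B)^2$ under $R$. Its restriction to the slice is therefore $\alpha\det S+\beta S(w,w)$ for some scalars $\alpha,\beta$. The singular locus of $Y_1$ has codimension at least five, while those of $\det S$ and $S(w,w)$ have codimensions three and four. Hence $\alpha\beta\neq0$.
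\end{proof}

\begin{coro}\label{local}
Over the union of the five largest orbits, the following hold.
\begin{enumerate}
\item $Y_5$ is the singular scheme of $Y_1$, and $Y_{10}$ is the singular locus of $Y_5$.
\item Transversally to $O_{10}$, we have $\Phi=\det(m)-w_0^2$, where $m$ is a generic $3\times3$ matrix.
\item $O_{10}$ has a connected equivariant double cover, in which the normalization $\tilde Y_{10}$ of $Y_{10}$ is smooth. Transversally to $O_{14}$, the map $\tilde Y_{10}\to Y_{10}$ is $B\to B/\pm1$.
\end{enumerate}
\end{coro}

\begin{proof}
On the slice, the Jacobian equations are $\mathrm{adj}(S)=w\otimes w$ and $Sw=0$. By the fundamental theorems for $\SO_3$ \cite[II.9, II.17]{We}, they generate the ideal of $(B\otimes\CC^3)/\!/\SO_3$. This variety has codimension five, and its singular locus is $\{(b^2,0)\}=B/\pm1$. This proves (1).

A slice to $B/\pm1$ is given by $S=\diag(1,S')$ and $w=(w_0,w')$. Then (2) holds with $m=S'+\sqrt{-1}\,w'$, where $w'$ is viewed as a skew-symmetric matrix. So the normal cone of $Y_5$ along $O_{10}$ is a cone over $\PP^2\times\PP^2$, and its two rulings define a double cover. The element $\diag(-1,1,1,1)\in\GL(B)$ transposes $m$. Hence this cover is nontrivial over $(B\setminus0)/\pm1$, which proves (3).
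\end{proof}

This is the local model of $\SU_C(2)$ at the trivial bundle, as described in \cite{La}.

\subsection{Special pairs}
Let $\cH$ be the variety of pairs $(y,[w])\in\bS\times\QQ^{12}$ such that $y$ modulo $w$ is a nonzero pure spinor $s$. Write $y=s+u\wedge w$. The dimension of $\cH$ is $12+16+32=60$. Let $K\subset\CC^{12}$ be the annihilator of $s$, and choose a pure spinor $s'$ whose annihilator is transverse to $K$. Then
$$u=(\phi+\psi+\chi)\cdot s',\qquad\phi\in K,\quad\psi\in\wedge^3K,\quad\chi\in\wedge^5K.$$
Changing these choices adds a multiple of $\phi$ to $\psi$ and modifies $\chi$, up to scalars. All such modifications are induced by the stabilizer of $(s,[w])$, which also contains $\SL(K)$.

Call the pair \emph{special} if $\phi\ne0$ and the image $\bar\psi\in\wedge^3(K/\phi)$ is nonzero and decomposable. By the preceding remarks, the special pairs form one $G_1$-orbit $\cP$, of codimension three in $\cH$. The pairs with $\phi\neq0$ and $\bar\psi$ indecomposable form an open orbit $\cH^\circ$, whose complement has codimension three.

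For $\tau\ne0$, put $(a_1,a_2,a_3,c)=(e_3,e_5,e_6,e_0)$, $(b_1,b_2,b_3)=(e_3+\tau f_4,\,e_5-\tau f_2,\,e_6-\tau f_1)$, and
$$y_\tau=e_{356}+\tau^{-1}c\,(b_1b_2b_3-a_1a_2a_3)\cdot e_{124}.$$
Then $y_\tau$ tends to $y_0$ when $\tau\to0$. Identify $\bS$ with $\wedge^+\langle a_i,b_j,c\rangle$ by acting on $e_{124}$. Up to the action of the diagonal torus,
\begin{equation}\label{three}
y_\tau=a_{123}b_{123}+c\,a_{123}+c\,b_{123},\qquad W=\langle a_1,a_2,a_3,c\rangle.
\end{equation}
In particular, the pairs $(y_\tau,W)$ with $\tau\ne0$ belong to a single $G_1$-orbit $\Omega$.

\begin{lemma}\label{special}
\begin{enumerate}
\item $\cP$ maps onto $O_{10}$, and this map lifts equivariantly to $\tilde Y_{10}$.
\item The pair $(y_\tau,[w])$ is special for general $w\in W$, and $\Omega\to O_{10}$ is finite \'etale.
\item $O_{10}$ satisfies the hypotheses of Lemma \ref{conn}.
\item $\cH^\circ$ maps onto $O_5$.
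\end{enumerate}
\end{lemma}

\begin{proof}
Take $w=a_1$ in \eqref{three}. Then $s=cb_{123}$ and we can choose $s'=a_{23}$. Up to signs, $\phi=c$ and $\psi=b_{123}$, so this pair is special. The image of $\cP$ is thus an orbit of dimension at most $57$ with $y_0$ in its closure. It is not $O_{14}$, because $\SL_3\times\SL_3$ fixes $y_\tau$. So it is $O_{10}$.

The variety $\cP$ is an iterated fibration over $\QQ^{12}$. The fibers are the punctured cone of pure spinors, $\CC^6\setminus0$, the punctured cone over $G(3,5)$, and affine spaces. Hence $\cP$ is simply connected and the lift exists. It is equivariant because $G_1$ is connected.

The map $a_1\mapsto a_1+\lambda c$, followed by $\exp(-\lambda a_{23})$, also fixes $y_\tau$. So the general $w\in W$ gives a special pair. The fibers of $\cP\to O_{10}$ have dimension three, so $\PP(W)$ is the closure of a component of one of them. This gives (2).

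Each of the ten monomials $1$, $a_ib_j$ differs in at least four indices from each monomial in \eqref{three}. The corresponding coordinates therefore vanish on $\fl y_\tau$, and they span the conormal space. A conormal vector $\lambda+\omega$, with $\omega$ a $3\times3$ matrix, is pure exactly when $\omega$ has rank at most one. So the pure directions have dimension $5=7-2$, and the others have dimension $9\le11-2$. This gives (3).

Finally, the closure of the image of $\cH$ has dimension at most $60$, so it is $Y_5$ or $Y_{10}$. It contains the line $y_\tau+\CC a_1b_1$, which is not tangent to $Y_{10}$.
\end{proof}

\section{An abelian fourfold}\label{sab}

\subsection{A Kostant section}
Let
$$\nu=y_0+e_{068}+e_{158}+e_{248}+e_{01238}\in\Delta.$$
The weights of these eight monomials form a base of the root system $E_8$. Indeed, the monomials with indices $01238$, $356$, $248$, $01346$, $158$, $02345$, $068$ form a chain, and $01256$ is attached to $248$. So $\nu$ is regular nilpotent. Write $|I|$ for the sum of the indices in $I$. It equals $14$ for all eight monomials.

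\begin{lemma}\label{kostant}
There is a space $\fa$, spanned by monomials $e_I$ with $8\in I$ and $|I|>14$, such that $\nu+\fa\to\Delta/\!/G_0$ is an isomorphism. If the coefficient of $e_I$ is given weight $|I|-14$, then invariants of degree $d$ have weight $d/2$.
\end{lemma}

\begin{proof}
The grading in which $e_i$ has weight $i$ gives $e_I$ the weight $|I|-29/2$. It is proportional to the grading by a principal $\fsl_2$-triple through $\nu$. Therefore $[\fso(V),\nu]$ contains all $e_I$ with $|I|\le14$. If $|I|>14$ and $8\notin I$, then $e_I$ has degree at least two in $W$, so it lies in $\fl y_0$. Hence $\Delta=[\fso(V),\nu]+e_8\wedge\Delta'$, and $[\fso(V),\nu]$ has a complement $\fa$ of the stated form. Any graded complement gives a section of the quotient map \cite{KR}.
\end{proof}

From now on we take our stable spinors in $\nu+\fa$. Then $v_o=y_0$, so $o\in T_v$.

\subsection{The double cover}
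Let $A_v=D_{\tilde Y_{10}}(v)$, with projection $\pi:A_v\to X_v$. By \S\ref{s14} and Lemmas \ref{transv} and \ref{conn}, $A_v$ is a smooth connected projective fourfold. The covering involution $\iota$ has isolated fixed points, one over each point of $T_v$.

\begin{lemma}
The group $\bar H$ acts freely on $T_v$.
\end{lemma}

\begin{proof}
Suppose that $h\ne1$ fixes a point of $T_v$. After conjugation, this point is $o$ and $v_o=y_0$. The derivative of $v$ is an $h$-equivariant isomorphism $T_o\QQ\simeq\bS/\fl y_0$. The fixed space of $h$ in $T_o\QQ$ has dimension at most seven. By Proposition \ref{slice}, $h$ preserves $B$, and it has the same eigenvalues on $\bS/\fl y_0$ as on $S^2B\oplus\wedge^3B$. If $-1$ has multiplicity $0,1,2,3,4$ on $B$, the fixed space there has dimension $14,8,8,10,10$. This is a contradiction.
\end{proof}

\begin{prop}\label{abelian}
With the origin over $o$, $A_v$ is an abelian variety, $\iota=-1$, and $T_v$ has $256$ points.
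\end{prop}

\begin{proof}
Let $\cN$ be the normal bundle of $X_v\setminus T_v$ in $\QQ$, and apply Corollary \ref{local}(2). The Hessian of $Qu_v$ has rank one on $\cN$. If $\cN'$ is its kernel, then $(\cN/\cN')^2=\cO(4)$. The cubic term $S^3\cN'\to\cO(4)$ is everywhere a $3\times3$ determinant, so $c_1(\cN')=12h$ rationally. Thus $c_1(\cN)=14h=c_1(\QQ)$, and $c_1(A_v)=0$ in real cohomology.

By Yau's theorem and Bochner's principle, the holomorphic forms on $A_v$ are parallel. So $h^i(\cO_{A_v})\le\binom4i$. The holomorphic Lefschetz formula and the previous lemma give
$$16\le\frac{|T_v|}{16}=\sum_i(-1)^i\,\mathrm{tr}\big(\iota\mid H^i(\cO_{A_v})\big)\le\sum_i\binom4i=16.$$
Hence $A_v$ has four independent parallel one-forms, and it is a complex torus.
\end{proof}

\section{The trigonal curve}\label{scurve}

\subsection{Its equation}
Let $\Pi_0=\PP(W\oplus\CC e_8)$, with the affine chart
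$$z=[e_0-x_3e_3-x_5e_5-x_6e_6-x_8e_8].$$
We obtain $v_z$ by substituting $x_3e_3+x_5e_5+x_6e_6+x_8e_8$ for $e_0$. For every $v\in\nu+\fa$ this gives
$$v_z=\exp(\omega)\wedge(e_{356}+u\wedge e_8),\qquad\omega=x_3e_{12}+x_5e_{14}-x_6e_{24},$$
for some $u\in\wedge^+\langle e_1,\ldots,e_6\rangle$. Let $C_v^\circ$ be the subscheme of the chart on which $(v_z,[e_8])$ is special.

\begin{prop}\label{equation}
The scheme $C_v^\circ$ is isomorphic to the curve \eqref{thorne}, with each $p_d$ replaced by some invariant $c_d$ of degree $d$. Its closure $\Gamma_0=C_v^\circ\cup\{o\}$ has degree eight and spans $\Pi_0$.
\end{prop}

\begin{proof}
First take $v=\nu$. The substitution gives
\begin{align*}
u={}&e_{24}+x_6e_{1245}+x_3e_{36}+x_5e_{56}+e_{15}-x_5e_{1235}-(x_6+x_3^2)e_{1236}+(x_8-x_3x_5)e_{1256}\\
&+(x_8+x_3x_5)e_{1346}-x_5^2e_{1456}+x_8e_{2345}-x_3x_6e_{2346}+x_5x_6e_{2456}.
\end{align*}
Here $K=\langle e_3,e_5,e_6,f_1,f_2,f_4\rangle$, and we choose $s'=e_{124}$. The first two terms give $\phi=f_1-x_6e_5$, and the next two give $\chi$. The others give
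\begin{align*}
\psi={}&e_5f_2f_4+\big(-x_5e_{35}-(x_6+x_3^2)e_{36}+(x_8-x_3x_5)e_{56}\big)f_4\\
&+\big((x_8+x_3x_5)e_{36}+x_5^2e_{56}\big)f_2+\big(-x_8e_{35}+x_3x_6e_{36}+x_5x_6e_{56}\big)f_1.
\end{align*}
Setting $f_1=x_6e_5$, we find $\bar\psi=e_5\wedge\beta+e_{36}\wedge\big((x_8+x_3x_5)f_2-(x_6+x_3^2)f_4\big)$, where
$$\beta=f_2f_4+x_5e_3f_4+(x_8-x_3x_5)e_6f_4+x_5^2e_6f_2+x_3x_6^2e_{36}.$$
In the chart where the coefficient of $e_5f_2f_4$ is one, $G(3,5)$ is defined by three Pl\"ucker equations. They read
\begin{equation}\label{cusp}
x_6+x_3^2=0,\qquad x_8+x_3x_5=0,\qquad x_5^3+x_3x_6^2=0.
\end{equation}

Now let $v\in\nu+\fa$ be arbitrary, and give $x_i$ weight $i$. Every coefficient in this computation is weighted homogeneous in the $x_i$ and the coordinates of $\fa$, all of which have positive weights. The coefficients of $f_1$ in $\phi$ and of $e_5f_2f_4$ in $\bar\psi$ have weight zero, so they are still equal to one. Hence $C_v^\circ$ is defined by the equations \eqref{cusp}, modified by terms of lower weight in the $x_i$.

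The first two equations eliminate $x_6$ and $x_8$. A change of variables $x=-x_3+\alpha$, $y=x_5+\alpha'x_3+\alpha''$ puts the third in the required form. Such a curve is integral, with one place $p$ at infinity, and $x_i$ has a pole of order $i$ at $p$. This gives the last assertion.
\end{proof}

\subsection{Its Jacobian}
By Lemma \ref{special}(1), $C_v^\circ$ lies in $X_v$ and lifts to $A_v$. Let $C_v\subset A_v$ be the closure of the lift. It has degree eight for $\pi^*\cO(1)$, and its point at infinity is the origin.

We use the Matsusaka--Ran criterion \cite[11.8.1]{BL}: if an irreducible curve generates an abelian variety $A$ and has degree $\dim A$ for a polarization $\Theta$, then it is smooth and $(A,\Theta)$ is its Jacobian.

\begin{prop}\label{jac}
For $v$ stable, $C_v$ is smooth of genus four, $A_v$ is its Jacobian, and $\pi:A_v\to\PP(V)$ is given by $|2\Theta|$. For very general $v$, $A_v$ is simple.
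\end{prop}

\begin{proof}
First choose $v$ such that $p_{30}$ is the only basic invariant that does not vanish. Such elements are regular semisimple \cite[\S\S6, 9]{Ko}. Since $A_v$ contains no rational curve, $c_{30}\neq0$, and $C_v$ is birational to $y^3=x^5+1$. The Jacobian of this curve is simple, because its CM type $\{1,2,4,7\}\subset(\ZZ/15)^\times$ has trivial stabilizer. So $A_v$ is simple for this $v$, and hence for very general $v$.

Suppose that $A_v$ is simple. Then the involutions in $\bar H$ act on $A_v$ with linear part $\pm1$, and they permute $A_v[2]$ transitively. So $\pi^*\cO(1)$ is invariant under translation by $A_v[2]$, and its class is $2\Theta$ for some polarization $\Theta$ \cite[2.5.6]{BL}. As $\Theta\cdot C_v=4$, the criterion applies.

For any stable $v$, a limit of these curves contains $C_v$ and has the same degree. So $C_v$ still has class $\Theta^3/6$ for a principal polarization $\Theta$, and the criterion applies again. Finally, $X_v$ spans $\PP(V)$ because $V$ is an irreducible $H$-module.
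\end{proof}

\begin{lemma}
The pointed curve $(C_v,p)$ is isomorphic to the curve \eqref{thorne}.
\end{lemma}

\begin{proof}
The substitution $p_d\mapsto c_d$ defines a graded endomorphism $\gamma$ of $\fc/W_\fc$. By Proposition \ref{jac}, it preserves the complement of the discriminant $\delta$. Since $\delta$ is irreducible, $\gamma^*\delta$ is a nonzero scalar multiple of $\delta$. Hence $\gamma$ sends a small loop around a general point of $\{\delta=0\}$ to a simple loop around a smooth point of it. The monodromy of that loop in $W_\fc$ is a reflection, so its square is trivial.

It follows that $\gamma$ lifts to the complement of the reflection hyperplanes, and then to $\fc$ by normality. The lift is homogeneous of degree one, hence linear. It is invertible since it preserves $\delta$ up to a scalar, and it normalizes $W_\fc$. So it belongs to $\CC^*\cdot W_\fc$, and $c_d=t^dp_d$ for a constant $t\neq0$.
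\end{proof}

This proves the first two lines of Theorem \ref{A}.

\section{The two moduli spaces}\label{smod}

Write $C=C_v$. By Proposition \ref{jac}, the theta map embeds $M=\SU_C(2)$ in $\PP(V)$, with $X=X_v$ and $\Pi_0=\Pi(\cO(p))$.

\subsection{The even moduli space}

\begin{prop}\label{planes}
For every $L\in J^1$, the space $\Pi(L)$ is contained in $M_v$.
\end{prop}

\begin{proof}
The statement is closed in $v$, so we may suppose that $A_v$ is simple. Consider the flags $x\in\Pi\simeq\PP^4\subset\QQ$ such that $(v_x,\Pi/x)$ belongs to the orbit $\Omega$. By Lemma \ref{special}, they form a finite \'etale cover of $X\setminus T_v$, and $\Pi\subset M_v$ for each of them. Since $(y_0,W)\in\bar\Omega$, Lemma \ref{transv} shows that $(o,\Pi_0)$ lies in an irreducible component $\cF$ of their closure.

We claim that every $\Pi$ occurring in $\cF$ is some $\Pi(L)$. Join $(o,\Pi_0)$ to a given point of $\cF$ by a family $(x_t,\Pi_t)$ over a smooth connected curve. For $z\in\Pi_t\setminus x_t$, the line $\overline{zx_t}$ belongs to $N_v$, so $(v_z,\overline{zx_t})$ defines a point of $\cH$. Near a point of $C_v^\circ\subset\Pi_0$, this pair is special on the locus defined by three equations in $(t,z)$. For $t=0$ they cut out the smooth curve $C_v^\circ$. So they define a surface which is smooth over the base. Take its closure, which is a flat family of curves $\Gamma_t\subset\Pi_t\cap X$.

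By (M2), the fiber at $t=0$ is supported on $\Gamma_0$, and it is generically reduced. Hence for general $t$, the curve $\Gamma_t$ is irreducible, has degree eight, and spans $\Pi_t$. It lifts to $A_v$ by Lemma \ref{special}(1). By the Matsusaka--Ran criterion and Torelli's theorem, the lift is a translate of $\pm C$. So $\Pi_t$ is some $\Pi(L)$ for general $t$, and therefore for all $t$. This proves the claim.

We get a rational map $\cF\dashrightarrow J^1$. It is not constant, because the spaces $\Pi$ cover $X$. Since \'etale covers of $A_v\setminus A_v[2]$ extend to $A_v$, the variety $\cF$ is dominated by an abelian variety. As $J$ is simple, the map is dominant.
\end{proof}

\begin{prop}\label{even}
For $v$ stable, $M_v=\SU_C(2)$.
\end{prop}

\begin{proof}
Choose a bundle $F$ as in (M4), and a point $c$ at which its sixteen maximal subbundles have distinct fibers. After a twist, $\det F=\cO(c)$. Each of these subbundles $L^{-1}$ is contained in one Hecke transform of $F$ at $c$, and this transform lies in $\Pi(L)$. So the Hecke line of $F$ has sixteen points on $M_v$.

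By Corollary \ref{local}, $M_v$ is the singular locus of $Qu_v$, so it is cut out in $\PP(V)$ by equations of degree at most four. It therefore contains the line. These lines cover a dense subset of $M$, so $M\subset M_v$. Both varieties are integral of dimension nine.
\end{proof}

\subsection{The odd moduli space}

\begin{proof}[End of the proof of Theorem \ref{A}]
By Lemma \ref{special}(4), the lines parametrized by $N_v$ lie in $M$ and cover it. Since $\cH\setminus\cH^\circ$ has codimension three, those meeting $X$ form a family of dimension at most seven. By (M3), a general line of $N_v$ is thus a Hecke line at a well-defined point $c\in C$. As $N_v$ is Fano, $c$ is constant.

So $N_v$ lies in the image of the Hecke morphism $\SU_C(2,\cO(c))\to G(2,V)$, and equals it for dimension reasons. This morphism is finite because the source has Picard number one, and it is birational onto $N_v$ by (M3). Since $N_v$ is smooth, it is an isomorphism.

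If the Hecke line of $F$ passes through $o=\pi(0)$, then $\cO\subset F$, so this line lies in $\Pi(\cO(c))$. But all the lines through $o$ in $\Pi(\cO(p))$ belong to $N_v$. Hence $c=p$.
\end{proof}

\section{The Coble quartic of an arbitrary curve}\label{squartic}

In this section $C$ is any non-hyperelliptic genus four curve, and $M\subset Z\subset\PP(V)$ are as in Theorem \ref{B}. ``Invariant'' refers to the Heisenberg group. We need some further known facts.
\begin{enumerate}
\item[(Q1)] The spaces $S^2V^\vee$ and $H^0(\cO_M(2))$ have bases of eigenvectors $q_\kappa$ and $d_\kappa$, indexed by the even theta-characteristics, whose characters agree and determine $\kappa$. Here $d_\kappa$ is the Pfaffian of the cohomology of $\mathcal End_0(F)\otimes\kappa$. The smooth quadric $q_\kappa=0$ contains $M$ if and only if it contains $X$, if and only if $h^0(\kappa)>0$ \cite{Be1}. This happens for at most one $\kappa$, and then we write $q=q_\kappa$.
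\item[(Q2)] Every equivariant map $V\to S^3V^\vee$ is the gradient of an invariant quartic \cite[Proposition 1]{Be2}.
\item[(Q3)] For $0\ne\eta\in J[2]$, each of the two fixed spaces $\PP_\eta\simeq\PP^7$ meets $M$ along the Kummer variety of the Prym variety $P_\eta$ \cite{vGP,OP}.
\item[(Q4)] If $Z=\PP^{15}$, then $S^kV^\vee\to H^0(\cO_M(k))$ is onto for $k\le4$ \cite{Be1,OP,vGP}. The cubics through $M$ are the polars of one invariant quartic, which restricts to the Coble quartic on each $\PP_\eta$ \cite{OP}.
\item[(Q5)] The Kodaira--Spencer map $H^1(C,T_C)\to H^1(M^s,T_{M^s})$ is an isomorphism \cite{Hi}. In particular, $J[2]$ acts trivially on the target.
\end{enumerate}

If $Z=\PP^{15}$, call every $\eta\ne0$ \emph{good}. If $Z$ is a quadric, call $\eta$ good when $\kappa\otimes\eta$ is odd. For good $\eta$ we have $\PP_\eta\subset Z$, and $P_\eta$ has no vanishing theta-null by the Schottky--Jung relations. So the Coble quartic is the only quartic of $\PP_\eta$ singular along $M\cap\PP_\eta$ \cite{Be2}. Its Hessian has rank four at the smooth points of this Kummer variety \cite{NR2,La}.

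\subsection{The Hessian}

\begin{lemma}\label{exists}
There is a nonzero invariant quartic $F$ on $Z$ which is singular along $M$.
\end{lemma}

\begin{proof}
By (Q4), we may suppose that $Z$ is a quadric. If some cubic through $M$ is not divisible by $q$, then (Q2) provides $F$. Otherwise $S^3V^\vee\to H^0(\cO_M(3))$ is onto, since $816-16=800$. By (Q2), there is then an invariant quartic such that
\begin{equation}\label{lagrange}
dF=d_\kappa\,dq\quad\text{along }M.
\end{equation}
It is not a scalar multiple of $q^2$, so it is nonzero on $Z$.
\end{proof}

Let $\cN$ be the normal bundle of $M^s$ in $Z$. Its rank $r$ is $6$ or $5$, and $\det\cN=\cO(2r)$ by adjunction.

\begin{prop}\label{hessian}
For any $F$ as in Lemma \ref{exists}, the Hessian is an isomorphism $\cN\simeq\cN^\vee(4)$. In particular, $M$ is an irreducible component of $\Sing(F)$.
\end{prop}

\begin{proof}
The determinant of the Hessian is a regular function on $M^s$, hence a constant. It suffices to evaluate it at one point.

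There is a good $\eta$ such that $F$ does not vanish on $\PP_\eta$. For $Z=\PP^{15}$ this is (Q4). On the quadric, the invariant quartics form an irreducible $50$-dimensional representation of $W(E_8)$ \cite[\S9.7]{BBFM}. Those vanishing on all the good $\PP_\eta$ form a proper submodule, which must be zero.

Choose a good $\eta'\ne\eta$ orthogonal to $\eta$ for the Weil pairing. It acts on $M\cap\PP_\eta=P_\eta/\pm1$ by a translation of order two, so it fixes a point $x$. A noncyclic subgroup of $J[2]$ has no fixed point on $X$, so $x\in M^s$. The eigenspaces of $\langle\eta,\eta'\rangle$ on $\cN_x$ are orthogonal for the Hessian. Near $x$, the fixed locus of this group is a $\PP^3$ in $Z$ and a point in $M$. So the invariant part $\cN_x^0$ has dimension three.

For each good $\epsilon\in\langle\eta,\eta'\rangle$, the fixed space $\cN_x^\epsilon\supset\cN_x^0$ is the four-dimensional normal space to the Kummer threefold in $\PP_\epsilon$. There are $r-3$ such elements $\epsilon$, so these spaces span $\cN_x$. On each of them the Hessian is that of a multiple of the Coble quartic, hence it is zero or nondegenerate. It is nondegenerate on $\cN_x^\eta$, therefore on $\cN_x^0$, and therefore on all of them.
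\end{proof}

\subsection{Uniqueness}
Let $\cN_\PP$ be the normal bundle of $M^s$ in $\PP(V)$. By (M1), $H^1(M^s,\cO)=0$. The Euler sequence and (Q5) then give an exact sequence
\begin{equation}\label{hilb}
\fsl(V)\longrightarrow H^0(\cN_\PP)\longrightarrow H^1(C,T_C).
\end{equation}

\begin{lemma}\label{cubics}
If $Z$ is a quadric, every cubic through $M$ is divisible by $q$.
\end{lemma}

\begin{proof}
Otherwise, by (Q2), some $F$ as above is singular along $M$ as a quartic of $\PP(V)$. By Proposition \ref{hessian}, its Hessian defines an equivariant projection $\cN_\PP\to\cN$. By \eqref{hilb}, each nontrivial character of $J[2]$ occurs at most once in $H^0(\cN_\PP)$. The eigenvectors in $S^2_0V\subset\fsl(V)$ have nontrivial characters, and by (Q1) they are not tangent to $Z$ along $M$. So their characters do not occur in $H^0(\cN)$, and the projection kills them. This is absurd, since they generate $\cN_\PP$.
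\end{proof}

\begin{prop}\label{unique}
Every quartic $G$ on $Z$ that is singular along $M$ is a multiple of $F$.
\end{prop}

\begin{proof}
Suppose that $Z$ is a quadric. By Lemma \ref{cubics}, we can choose $F$ as in \eqref{lagrange}. Along $M$ we have $dG=\mu\,dq$, with $\mu\in H^0(\cO_M(2))$. By (Q1), we can subtract multiples of $F$ and $q$ from $G$ so that $\mu=0$. Then $q$ divides the partial derivatives of $G$, hence $G$ itself.

If $Z=\PP^{15}$, we may suppose that $G$ is a Heisenberg eigenvector. By (Q4), $dG=a\cdot dF$ for a unique constant matrix $a$. It is an eigenvector for conjugation, hence a multiple of a lift of some $\eta\in J[2]$. If $\eta\ne0$, the symmetry of second derivatives shows that $F$ is a sum of two quartics, one on each eigenspace of $\eta$. Then $\Sing(F)$ is the join of two Kummer threefolds, which has dimension seven and cannot contain $M$.
\end{proof}

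\subsection{The singular scheme}

\begin{lemma}\label{quintics}
The map $S^kV^\vee\to H^0(\cO_M(k))$ is onto for all $k\ge3$, and the ideal of $M$ is generated in degrees at most five.
\end{lemma}

\begin{proof}
We know the surjectivity for $k=3$, and for $k=4$ when $Z=\PP^{15}$. Let us prove it for $k=4$ when $Z$ is a quadric. In the universal deformation of $(C,\kappa)$, write $q_\kappa|_M=\sigma d_\kappa$. Let $\rho$ be the Pfaffian of the cohomology of $\kappa$, so that $\theta_\kappa(0)=\rho^2$ up to a unit. At the trivial bundle, again up to units, $q_\kappa=\theta_\kappa(0)^2=\rho^4$ and $d_\kappa=\rho^3$. Hence $\sigma=\rho$. The differential of $\rho$ is the Wronskian of the two sections of $\kappa$ \cite{Na}, which is nonzero.

So some first order deformation of $C$ gives a section of $\cN_\PP$ that $dq$ maps to $d_\kappa$. Together with $\fsl(V)$, this shows that $H^0(\cN_\PP)\to H^0(\cO_M(2))$ is onto. By \eqref{hilb}, $h^0(\cN)\le255+9-136=128$. By Propositions \ref{hessian} and \ref{unique}, at most $129=3740-3611$ independent quartics on $Z$ contain $M$. This is the required surjectivity.

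By (M1) and Kodaira vanishing, $\bigoplus_kH^0(\cO_M(k))$ is a Gorenstein ring. Its Betti numbers over $\mathrm{Sym}(V^\vee)$ satisfy $\beta_{i,j}=\beta_{6-i,12-j}$. Since $M$ lies on at most one quadric, $\beta_{i,j}=0$ for $i\ge2$ and $j\le i+1$. So this module has generators in degrees at most four and relations in degrees at most five. This proves the first assertion. The quotient of this module by the coordinate ring of $M$ is zero or $\CC(-2)$. As $\mathrm{Tor}_2(\CC(-2),\CC)$ lies in degree four, the second assertion follows.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{B}]
Let $\Xi$ be the space of vector fields on the cone over $Z$ with quadratic coefficients. Its dimension is $16\cdot136=2176$ if $Z=\PP^{15}$, and $16\cdot135-800=1360$ if $Z$ is a quadric. By Lemma \ref{quintics}, the quintics on $Z$ containing $M$ form a space of the same dimension:
$$15504-13328=2176,\qquad14688-13328=1360.$$
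It is therefore enough to show that $\xi\mapsto\xi F$ is injective on $\Xi$. Indeed, the Jacobian ideal of $F$ will then contain all these quintics, which cut out $M$ as a scheme.

Suppose that $\xi F=0$. The local flow of $\xi$ preserves each component of the critical locus of $F$. By Proposition \ref{hessian}, it preserves the cone over $M$, hence also the cone over $X=\Sing(M)$. So $\xi$ induces a section of $T_J\otimes\cO(2\Theta)$ which is invariant under $-1$. This section vanishes, because second order theta functions are even and constant vector fields are odd.

Hence on the cone over $X$ we have $\xi=l\,\varepsilon$, where $\varepsilon$ is the Euler field and $l$ is a linear form. By (Q1), the quadrics through $X$ vanish on $Z$, so this equality holds on the cone over $Z$. Then $0=\xi F=4lF$, and $\xi=0$.
\end{proof}

\begin{remark}
For $Z=\PP^{15}$, the sixteen polars of $F$ thus generate the ideal of $M$ in all degrees $\ge5$. They cannot do so in degree four, where this ideal has dimension $265>16^2$.
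\end{remark}

\section{A net of Coble quadrics}\label{squadric}

Let $\ell\in\fso(V)$ represent a point of $OG(2,16)$, and put $\ell_k=\ad(v)^k\ell$. For $k$ even, the derivative of $G_k$ at $\ell$ in the direction $[\xi,\ell]$ is $2\langle\xi,[\ell,\ell_k]\rangle$. So $G_k$ is singular at $\ell$ if and only if $[\ell,\ell_k]=0$.

\begin{prop}
If $v$ is stable and $[\ell]\in N_v$, then $[\ell_i,\ell_j]=0$ for $i+j\le8$.
\end{prop}

\begin{proof}
Use the standard coordinates on the root system $E_8$. We may suppose that $\ell$ has weight $(1,1,0^6)$, and that the pure spinor $v_U$ has weight $\alpha=\frac12(-1,-1,1^6)$. Grade $\fe_8$ by the scalar product with $\frac12(5,5,1^6)$. Then $v$ has components of degree $\ge-1$. The top degree is five, and this piece is spanned by $\ell$. The piece of degree four is spanned by $\ell_1\neq0$.

The bracket $[\ell_i,\ell_j]$ has components of degree $\ge10-i-j$, and lies in $\Delta$ when $i+j$ is odd. So it vanishes for $i+j\le5$. Moreover, if all brackets with $i+j=n-1$ vanish, then applying $\ad(v)$ shows that those with $i+j=n$ agree up to sign. For $n$ even they vanish, since one of them is $[\ell_{n/2},\ell_{n/2}]$. It only remains to prove that $[\ell,\ell_7]=0$.

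The degree $-1$ part of $\Delta$ is the sum of the root space of $\alpha$ and a copy of $\CC^2\otimes\CC^6$. Using $\SL_2\times\SL_6$, we can assume that the degree $-1$ component $v_{-1}$ is supported on the roots
$$\tfrac12(1,-1,1,-1,(-1)^4),\qquad\alpha,\qquad\tfrac12(-1,1,-1,1,(-1)^4).$$
They form a base of type $A_3$, so $v_{-1}$ is a nilpotent element of a subalgebra $\fsl_4$. The irreducible $\fsl_4$-summands of $\fe_8$ have dimensions $1,4,6,15$, so $\ad(v_{-1})^7=0$. Hence $[\ell,\ell_7]$ has degree at least four, and
$$[\ell,\ell_7]=\mu(\ell)\,\ell_1$$
for some $H$-invariant section $\mu$ of $\cO_{N_v}(1)$.

Take $v\in\fc$. Then $\fso(V)$ has orthonormal coordinates $z_\beta$, indexed by the positive roots $\beta$ of $\fe_8$ with respect to $\fc$. The group $\bar H$ acts on them by the distinct nontrivial characters $\beta\bmod2$. For general $v$, the set of $z_\beta$ vanishing on $N_v$ is stable under $W_\fc$, hence empty. By (M3) and Theorem \ref{A}, the $120$ coordinates $z_\beta$ then form a basis of $H^0(\cO_{N_v}(1))$. So $\mu=0$ for general $v$, and for all stable $v$ by continuity.
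\end{proof}

\begin{proof}[End of the proof of Theorem \ref{C}]
For $v\in\fc$ we have $G_k=\sum_\beta\beta(v)^kz_\beta^2$. The quadrics vanishing on $OG(2,16)$ form the module $\wedge^4V\oplus S^2V$, which has $35+1$ independent invariants under $H$. Since $\ell^2=0$ on $\Delta$, these invariants are the $36$ quadrics $\sum_\beta f(\beta)z_\beta^2$, where $f$ is a quadratic form.

A linear relation between $G_4,G_6,G_8$ on $OG(2,16)$ is thus an identity $P(\beta(v))=f(\beta)$, with $P\in\langle t^4,t^6,t^8\rangle$. Take $v=(0,0,1,1,2,3,0,0)$. Evaluating on the roots $\epsilon_i\pm\epsilon_j$ gives
$$P(v_i+v_j)+P(v_i-v_j)=2P(v_i)+2P(v_j).$$
Hence $P(n)=n^2P(1)$ for $n=2,3,4$, which forces $P=0$. So the three quadrics are independent for this $v$, and therefore for general $v$.

Finally, for weight reasons $G_4(\ell)$ only depends on $v_U$. It is a nonzero $\Spin_{12}$-invariant quartic on $\Delta_U$, so $G_4$ is an equation of $Q_v$.
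\end{proof}

\begin{remark}
The quadric $Q_v$ is still determined by its full singular locus. For general $x\in\QQ$, the stabilizer of $v_x$ contains $G_2\times G_2$ \cite{Po}, and the lines through $x$ form a quadric $\QQ^{12}\subset\PP(V_7\oplus V_7')$. By invariance, $Q_v$ restricts to $q|_{V_7}$. This section is singular along two copies of $\QQ^5$, which lie in $\Sing(Q_v)$ by generic smoothness. No other quadric section of $\QQ^{12}$ is singular along both. So if a quadric $G$ is singular along $\Sing(Q_v)$, then $G/G_4$ is constant on each general $\QQ^{12}$, hence constant.
\end{remark}

\end{document}
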